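\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{Optimal spectral gaps in a fixed compact group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U_1,\ldots,U_d$ be independent Haar distributed elements of a fixed
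compact simple Lie group, and let $A_\pi=\sum_i(\pi(U_i)+\pi(U_i)^*)$ for an
irreducible representation $\pi$. The spectral gap conjecture predicts that
$\|A_\pi\|$ stays away from $2d$ for all nontrivial $\pi$. The strong
convergence phenomenon suggests that in high dimension it is close to the
Ramanujan value $2\sqrt{2d-1}$. Matrix concentration confirms these
predictions only when $\dim\pi$ is at most exponential in $d$.

In this paper, we reach dimensions that are triply exponential.
\begin{enumerate}[leftmargin=*,label=\arabic*.]
\item We prove that $\|A_\pi\|=(2+o(1))\sqrt{2d-1}$ as $d\to\infty$,
simultaneously in all irreducible representations whose dimension is between
quasipolynomial in $d$ and $\exp\exp\exp(o(d^{1/10}))$.
\item We deduce that $(\log\log\log N)^{10}$ random elements have a spectral
gap in all nontrivial irreducible representations of dimension at most $N$.
\item For fixed large $d$, we show that a random word of length $\ell$ is
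exponentially unlikely to be $\exp(-\ell^{1+\varepsilon})$-close to the
identity. The classical bound of Kaloshin and Rodnianski applies at scale
$\exp(-C\ell^2)$.
\end{enumerate}
The spectral gap conjecture itself is not settled here.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $U_1,\ldots,U_d$ be independent Haar distributed elements of a compact
group $G$. Every irreducible unitary representation $\pi$ of $G$ defines a
random matrix
$$
	A_\pi:=\pi(U_1)+\pi(U_1)^*+\cdots+\pi(U_d)+\pi(U_d)^*.
$$
Its natural limiting model is the adjacency operator of the $2d$-regular
tree, which has norm $2\sqrt{2d-1}$ \cite{Kes59}. How large can the dimension
of $\pi$ be before $\|A_\pi\|$ ceases to be governed by this model? The larger
the dimension, the less randomness there is per matrix entry.

Chen, Garza-Vargas, Tropp, and van Handel \cite{CGTV} showed that the limiting
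model is accurate for every stable representation of the symmetric group,
extending the strong convergence theorem of Bordenave and Collins \cite{BC19}.
Their polynomial method has since reached representations of quasiexponential
dimension of the symmetric and unitary groups \cite{Cas24,MdlS,CGV}. In all
these results the group grows with the representation, and the number of
random variables in the model exceeds the logarithm of the dimension.

The situation is very different when $G$ is a \emph{fixed} simple Lie group
such as $\mathrm{SU}(2)$; see \cite{vH25} for a discussion of this problem.
The model now depends on only $d\dim G$ real parameters, while $\dim\pi$ is
unbounded. It is a long-standing conjecture \cite{GJS99} that almost every
tuple has a \emph{spectral gap}, that is, that $\|A_\pi\|$ is bounded away from
$2d$ over all nontrivial $\pi$. A gap is known for tuples with algebraic
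entries that generate a dense subgroup \cite{LPS86,BG08,BdS16}, but these form
a null set. For random tuples, the matrix concentration argument of Alon and
Roichman \cite{AR94,Tro12} gives a gap when $d\gg\log\dim\pi$, and the
universality principle of \cite{BvH24} gives the sharp constant when $d$
exceeds a fixed power of $\log\dim\pi$.

In this paper, we replace the logarithm by a triple logarithm.
\begin{itemize}[leftmargin=*]
\addtolength{\itemsep}{.15cm}
\item We prove that $\|A_\pi\|=(2+o(1))\sqrt{2d-1}$ simultaneously in all
irreducible representations that are not too small and satisfy
$\log\log\log\dim\pi\ll d^{1/10}$.
\item We deduce that $(\log\log\log N)^{10}$ random elements have a spectral
gap in all nontrivial irreducible representations of dimension at most $N$.
\item We count the words of length $\ell$ that evaluate within distance
$\exp(-\ell^{1+\varepsilon})$ of the identity, at a nearly optimal exponential
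rate when $d$ is large in terms of $\varepsilon$. The estimate that governs the
spectral gap conjecture is the one at scale $\exp(-C\ell)$, while the
classical bound \cite{KR01} applies at scale $\exp(-C\ell^2)$.
\end{itemize}

These results fall short of the conjecture, since the number of generators must
still grow with the dimension. They also concern only the operator $A_\pi$,
and not arbitrary noncommutative polynomials.

\subsection*{Organization of this paper}

Section~\ref{sec:outline} describes the method, and section~\ref{sec:main}
states the results. Section~\ref{sec:basic} collects tools from harmonic
analysis. Sections~\ref{sec:words}--\ref{sec:count} bound the number of words
that are close to the identity. Sections~\ref{sec:cavity} and~\ref{sec:proof}
turn this count into a norm bound. The lower bound on the norm is proved in
Appendix~\ref{sec:lower}.

\subsection*{Notation}

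Throughout, $G$ is a compact connected Lie group with simple Lie algebra
$\mathfrak g$, and $d\ge3$. The constants $C,c>0$ depend only on $G$. They may
change from line to line unless they are numbered. The adjoint representation
acts unitarily on $\mathfrak g_{\mathbb C}$, and we put
$$
	\dist(x,y):=\|\Ad x-\Ad y\|,\qquad |x|:=\dist(x,e).
$$
This pseudometric is bi-invariant, and $|x|=0$ exactly when $x$ is central. A
ball of radius $\delta\le2$ has Haar measure comparable to $\delta^{\dim G}$.

The symbol $\pi$ always denotes an irreducible representation. We write $N_\pi$
for its dimension, and $\tau_\pi(x):=N_\pi^{-1}\tr\pi(x)$.

A \emph{letter} is one of the symbols $g_i^{\pm1}$, $1\le i\le d$, and $i$ is
its \emph{index}. Words are read from right to left and need not be reduced.
We write $w(U)$ for the value of the word $w$ at $g_i=U_i$. Finally,
$\varrho:=2\sqrt{2d}$.

\section{Outline}
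\label{sec:outline}

\subsection{Prelude: the moment method}

The normalized trace of $A_\pi^{2\ell}$ is the sum of $\tau_\pi(w(U))$ over all
words of length $2\ell$. A term is negligible unless $w(U)$ is very close to the
center. The basic quantity is therefore the number of \emph{near relations}
$$
	R(\ell,L):=\#\{w\text{ of length }2\ell:\ |w(U)|\le e^{-L}\},
$$
where $L$ is proportional to $\log N_\pi$. To control the norm, one needs a
sharp bound on $R(\ell,L)$ for $\ell$ of order $L$.

The obvious approach is a union bound. The entries of $w(U)$ are polynomials
of degree about $\ell$. Such a polynomial can be smaller than $e^{-L}$ on a set
of measure $e^{-cL/\ell}$, because its roots may cluster. As there are
$(2d)^{2\ell}$ words, the union bound works only up to $\ell\approx\sqrt L$.
This is the barrier in \cite{KR01}.

\subsection{Using the generators one batch at a time}

Our starting point is that the above loss depends on the degree of a word in
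a few chosen letters, rather than on its length.

\subsubsection*{\bf Step 1: words with few fresh letters}

Declare some letters \emph{fresh}, and condition on the others. A nondegenerate
word with $m$ fresh letters is a near relation with probability at most about
$e^{-cL/m}$. Thus all such words of length up to about $L/m$ can be excluded at
once. These words are very atypical, and do not in themselves control
$R(\ell,L)$.

\subsubsection*{\bf Step 2: small graphs are sparse}

We approximate the action on $G$ by a finite Schreier graph. An excess of near
relations forces a small subgraph of large degree, and in such a subgraph we
are free to choose atypical paths. Suppose that the old letters already give
clusters of about $e^{\ell}$ well separated vertices. Joining $m$ clusters by
fresh letters gives about $e^{m\ell}$ paths. By Step~1, their endpoints are
separated as long as $m\cdot m\ell\lesssim L$. Hence one batch of fresh letters
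improves
$$
	\ell\longmapsto\sqrt{\ell L}.
$$
After $\log\log L$ batches, $\ell$ is within a polylogarithmic factor of $L$.
This is the origin of the triple logarithm.

\subsubsection*{\bf Step 3: removing a generator}

The bound of Step~2 shows that only a tiny fraction $\nu$ of the eigenvalues of
$A_\pi$ are outliers. An outlier eigenvector lies almost entirely in the outlier
space of the matrix with one generator removed, and is correlated with that
generator. As the generator is independent of this space, only a fraction
$\nu^{1+c}$ of the vectors can do both. Iterating this observation closes the
remaining gap between $\ell$ and $L$, and finally removes all outliers.

\subsection{Related work}

The passage from a count of near relations to a spectral gap goes back to
Sarnak and Xue \cite{SX91}, and underlies the method of Bourgain and Gamburd
\cite{BG08,BG08b}. Benoist and de Saxc\'e \cite{BdS16} showed that a spectral
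gap is equivalent to nonconcentration near proper subgroups at scale
$e^{-C\ell}$. Fisher \cite{Fis06} proved a zero-one law for the gap, and
Varj\'u \cite{Var13} proved that every dense tuple has a gap that decays at most
polylogarithmically in the highest weight.

For finite simple groups of Lie type of bounded rank, much more is known about
expansion; see \cite{BG08b} and the recent works \cite{BB26,Sab26}. There,
the number of zeros of a polynomial is bounded regardless of their
multiplicity, so the barrier described above does not arise.

The idea of combining a sublevel set estimate with a union bound is due to
Kaloshin and Rodnianski \cite{KR01}. The path counting in Step~2 is a variant of
the Moore bound, and bounding the norm of a sparse graph by orienting its edges
is a standard device. The use of Schur orthogonality in Step~3 is in the
spirit of quasirandomness \cite{Gow08}.

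\section{Main results}
\label{sec:main}

\subsection{The norm}

Our main result is the following.

\begin{thm}
\label{thm:main}
There is a constant $C$ such that for all $d\ge3$ and $0<\varepsilon\le1$, the
following holds with probability at least $1-C/d$. We have
$$
	(1-\varepsilon)\,2\sqrt{2d-1}\le\|A_\pi\|\le
	(1+\varepsilon)\,2\sqrt{2d-1}
$$
simultaneously for all irreducible representations $\pi$ such that
$$
	(\varepsilon^{-1}\log d)^C\le\log N_\pi\le
	\exp\exp(\varepsilon d^{1/10}).
$$
\end{thm}

Some lower bound on $N_\pi$ is necessary: for fixed nontrivial $\pi$, the matrix
$A_\pi/\sqrt d$ converges to a Gaussian matrix, whose norm is random. The small
representations can be included at the price of a logarithmic factor.

\begin{cor}
\label{cor:gap}
If $d\ge(\log\log\log N)^{10}$, then with probability at least $1-C/d$
$$
	\|A_\pi\|\le C\sqrt d\,(\log d)^C
$$
for all nontrivial irreducible representations of dimension at most $N$.
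\end{cor}

\begin{rem}
Let $G=\mathrm{SU}(n)$ with $n$ fixed. The irreducible components of
$U^{\otimes t}\otimes\bar U^{\otimes t}$ have dimension polynomial in $t$. Thus
$O((\log\log\log t)^{10})$ random gates form a $t$-fold tensor product expander
with high probability, where matrix concentration requires order $\log t$ gates.
\end{rem}

\subsection{Near relations}

The main input to Theorem~\ref{thm:main} is a count of near relations, in which
$r$ is the number of batches of fresh letters.

\begin{thm}
\label{thm:count}
There is a constant $C_0\ge1$ with the following property. Let $r\in\mathbb N$ and
$L\ge C_0^r\log^3d$. With probability at least $1-e^{-L^{1/3}}$,
$$
	R(\ell,L)\le C\ell^{\dim G}
	\big(2\sqrt{2d}+Cr^3\log^{3/2}d\big)^{2\ell}
	\quad\text{for all }1\le\ell\le\frac{L^{1-2^{-r}}}{C_0^r\log^2d}.
$$
\end{thm}

The words that reduce to the identity already contribute
$(2\sqrt{2d-1}-o(1))^{2\ell}$, so the rate is optimal up to the additive term.
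For bounded $r$, the theorem has consequences for a fixed number of generators.

\begin{cor}
\label{cor:fixed}
Fix $d\ge3$ and $0<\varepsilon<1$, and let
$x=2\sqrt{2d}+C\log^3(2/\varepsilon)\log^{3/2}d$. The following hold almost surely.
\begin{enumerate}[leftmargin=*,label=\arabic*.]
\item $R(\ell,\ell^{1+\varepsilon})\le x^{2\ell}$ for all sufficiently large $\ell$.
\item Whenever $N_\pi$ is sufficiently large, all but a fraction
$\exp(-(\log N_\pi)^{1-\varepsilon})$ of the eigenvalues of $A_\pi$ lie in
$[-x-1,x+1]$.
\end{enumerate}
\end{cor}

These statements are nontrivial once $d$ is large in terms of $\varepsilon$.

\section{Basic tools}
\label{sec:basic}

\subsection{Small values of analytic functions}

We use the following standard fact for finitely many spaces $\mathcal V$, all
determined by $G$.

\begin{lem}
\label{lem:small}
Let $\mathcal V$ be a finite-dimensional space of real-analytic functions on
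$G^k$. There are $C,c>0$ such that for all nonzero $p\in\mathcal V$ and
$\beta>0$, the set $\{|p|\le\beta\sup|p|\}$ has Haar measure at most $C\beta^c$.
\end{lem}

\begin{proof}
By \cite[Proposition 3.4]{KM98}, every point has a neighborhood on which this
inequality holds, with the supremum taken over that neighborhood. As $G^k$ is
connected, this supremum is a norm on $\mathcal V$, and so is equivalent to
$\sup|p|$. Now cover $G^k$ by finitely many such neighborhoods.
\end{proof}

\subsection{Characters}

The Weyl dimension formula gives $N_\pi\ge\prod_i(1+\lambda_i)$, where the
$\lambda_i$ are the coordinates of the highest weight. Therefore
\begin{equation}
\label{eq:zeta}
	\sum_\pi N_\pi^{-2}\le C.
\end{equation}

\begin{lem}
\label{lem:char}
$|\tau_\pi(x)|\le C|x|^{-C}N_\pi^{-c}$ for all $\pi$ and all noncentral $x$.
\end{lem}

\begin{proof}
Let $\Delta(y)\ge0$ be the squared modulus of the Weyl denominator. It is a
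polynomial in $\Ad y$, and the Weyl character formula gives
$|\tau_\pi(y)|\le C\Delta(y)^{-1/2}/N_\pi$.

Let $y$ be the product of $n=\dim G$ independent Haar random conjugates of $x$.
By Schur's lemma, $\EE\tau_\pi(y)=\tau_\pi(x)^n$. By a theorem of Ragozin
\cite{Rag72}, the law of $y$ is absolutely continuous when $x$ is noncentral.
Thus the analytic function $x\mapsto\EE\Delta(y)$ vanishes only on the center,
and the \L ojasiewicz inequality gives $\EE\Delta(y)\ge c|x|^C$. By
Lemma~\ref{lem:small}, we have $\Delta(y)\ge c|x|^C/N_\pi$ outside an event of
probability $CN_\pi^{-c}$. Hence
$|\tau_\pi(x)|^n\le CN_\pi^{-c}+C|x|^{-C}N_\pi^{-1/2}$.
\end{proof}

Consequently, there is a constant $C_1\ge1$ such that if
\begin{equation}
\label{eq:large}
	\log N_\pi\ge C_1(L+\ell\log d),
\end{equation}
then $|\tau_\pi(x)|\le(2d)^{-2\ell}$ whenever $|x|>e^{-L}$. Expanding the power,
we obtain
\begin{equation}
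\label{eq:trace}
	N_\pi^{-1}\tr A_\pi^{2\ell}\le R(\ell,L)+1.
\end{equation}
The next lemma allows us to go back from traces to near relations.

\begin{lem}[Test functions]
\label{lem:test}
For every $L\ge0$, there are weights $a_\pi\ge0$ with sum one such that
$\phi=\sum_\pi a_\pi\tau_\pi$ is nonnegative, $\phi(x)\ge c$ for $|x|\le e^{-L}$, and
$$
	\sum_{N_\pi\le N}a_\pi\le Ce^{-L}N^4\quad\text{for all }N.
$$
\end{lem}

\begin{proof}
Let $B=\{|x|\le2e^{-L}\}$, $f=\vol(B)^{-1/2}1_B$, and $\phi=f*f$. Then
$\phi(x)=\vol(B\cap xB)/\vol(B)$, which gives the pointwise bounds. As $f$ is a
symmetric class function of unit $L^2$-norm, $\phi$ has the stated form with
$a_\pi=|\int f\tr\pi|^2\le N_\pi^2\vol(B)$. The last claim follows from
\eqref{eq:zeta}.
\end{proof}

\subsection{Random rotations of a subspace}

We need to know that a short word in a random element nearly annihilates a
small subspace when compressed to it.

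\begin{lem}
\label{lem:rot}
Let $P$ be an orthogonal projection of rank $\nu N_\pi$ on the space of $\pi$.
Let $y\in G$, and let $U$ be Haar distributed. Then
$$
	\EE\|P\pi(u)P\|_{\HS}^2\le M\nu^{1+c}N_\pi,
$$
where $M=C$ if $u$ is one of $U^{\pm1}$, $UyU$, $U^{-1}yU^{-1}$, and
$M=C|y|^{-C}$ if $u$ is one of $UyU^{-1}$, $U^{-1}yU$.
\end{lem}

\begin{proof}
In every case $u=Vy'$, where $y'$ is fixed and the law of $V$ is conjugation
invariant. For instance, $UyU=(Uy)^2y^{-1}$. Moreover,
$|\EE\tau_\sigma(V)|\le MN_\sigma^{-c}$ for every irreducible $\sigma$. This follows
from the Frobenius--Schur formula when $V$ is the square of a Haar element, and
from Lemma~\ref{lem:char} when $V$ is a random conjugate of $y$.

Fix an integer $k$ with $2kc\ge4$. For independent copies of $V$, the product
$V_1^{-1}V_2\cdots V_{2k-1}^{-1}V_{2k}$ has a density bounded by
$\sum_\sigma N_\sigma^2|\EE\tau_\sigma(V)|^{2k}\le CM^{2k}$. Put
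$\Phi(X)=\EE\,\pi(V)X\pi(V)^*$ and $P'=\pi(y')P\pi(y')^*$. Schur orthogonality gives
$$
	\langle P',(\Phi^*\Phi)^kP'\rangle_{\HS}\le CM^{2k}
	\int_G\tr\big[P'\pi(g)P'\pi(g)^*\big]\,dg=CM^{2k}\nu^2N_\pi.
$$
As $\|P'\|_{\HS}^2=\nu N_\pi$, Jensen's inequality for the spectral measure of
$\Phi^*\Phi$ yields $\|\Phi P'\|_{\HS}^2\le CM^2\nu^{1+1/k}N_\pi$. The quantity to
be bounded equals $\langle P,\Phi P'\rangle_{\HS}$, so the claim follows from
Cauchy--Schwarz.
\end{proof}

\section{Words with few fresh letters}
\label{sec:words}

Given a set $J$ of indices, we call the letters with index in $J$
\emph{fresh}. Every word can be written uniquely as
$$
	w=x_ms_mx_{m-1}\cdots x_1s_1x_0,
$$
where the $s_i$ are fresh letters and the words $x_i$, which may be empty,
contain no fresh letters. We call $m$ the \emph{degree} of $w$. The word is
\emph{admissible} if, whenever $s_{i+1}=s_i^{-1}$, the word $x_i$ is reduced and
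has length one or two.

\begin{lem}
\label{lem:sep}
Let $w$ be admissible of degree $m\ge1$, let $w'=x'_{m'}s'_{m'}\cdots s_1'x_0'$ have
degree $m'\le m$, and let $\beta,\delta\in(0,1]$. Let $F$ be the sure event if $m'<m$
or $s_1\ne s_1'$, and otherwise let $F=\{\dist(x_0(U),x_0'(U))\ge\delta\}$. Then
$$
	\PP\big[F\cap\{\dist(w(U),w'(U))\le\beta\delta\}\big]\le Cm\beta^{c/m}.
$$
\end{lem}

\begin{proof}
We identify group elements with their images under $\Ad$, and write $x_i$ for
$x_i(U)$. Choose a homomorphism $z\mapsto a_z$ from the unit circle to $G$ whose
derivative is regular. Then $a_z^{\pm1}$ is a Laurent polynomial in $z$ of some
degree $h$, and its coefficient of $z^h$ is $v_\pm v_\pm^*$. Here $v_+$ and $v_-$ are
unit vectors in the highest and lowest root spaces.

Take a uniformly random $z$ and an independent Haar element $K_s$ for each fresh
letter $s$. We realize the fresh variables as
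$U_i=K_{g_i}a_zK_{g_i^{-1}}^{-1}$, which gives them the correct joint law. For
$s=g_i^{\pm1}$, the coefficient of $z^h$ in $s(U)$ is then $\xi_s\eta_s^*$, where
$\xi_s=K_sv_\pm$ and $\eta_s=K_{s^{-1}}v_\pm$. So the coefficient of $z^{mh}$ in $w(U)$ is
$$
	T=\theta\,(x_m\xi_{s_m})u^*,\qquad
	u=x_0^{-1}\eta_{s_1},\qquad
	\theta=\prod_{i=1}^{m-1}\eta_{s_{i+1}}^*x_i\xi_{s_i}.
$$
The coefficient $T'$ of $z^{mh}$ in $w'(U)$ vanishes if $m'<m$, and otherwise has
the same form with some unit vector $u'$. Testing against a vector orthogonal to
$u'$ gives $\|T-T'\|\ge|\theta|\,\|u\wedge u'\|$ if $m'=m$, while
$\|T-T'\|=|\theta|$ if $m'<m$.

Put $\gamma=\beta^{1/2m}$. We claim that each factor of $\theta$ has modulus at least
$\gamma$ outside an event of probability $C\gamma^c$. If $s_{i+1}\ne s_i^{-1}$, the two
vectors in the $i$th factor are independent. The factor is then distributed as one
of the four matrix coefficients $v_\pm^*Kv_\pm$ of a Haar element $K$, which do not
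vanish identically because $\Ad$ is irreducible. If $s_{i+1}=s_i^{-1}$, the factor is
$v_\mp^*K^{-1}x_iKv_\pm$. This is one of finitely many analytic functions of $K$ and
at most two other Haar elements. It does not vanish identically, because a
reduced word of length one or two takes every value in $G$. In both cases
Lemma~\ref{lem:small} gives the claim.

Next, let $m'=m$. We claim that on $F$ we have $\|u\wedge u'\|\ge\gamma\delta$ outside an
event of probability $C\gamma^c$. If $s_1\ne s_1'$, then $u$ and $u'$ are independent
given the letters that are not fresh, and Lemma~\ref{lem:small} applies
directly. If $s_1=s_1'$, then $\|u\wedge u'\|=\|yKv\wedge Kv\|$, where $y=x_0'x_0^{-1}$,
$K$ is Haar distributed, and $v\in\{v_+,v_-\}$. Consider the linear map that sends
a matrix $Y$ to the function $K\mapsto YKv\wedge Kv$. If $Y$ is in its kernel, then
every $Kv$ is an eigenvector of $Y$. The eigenvalue is constant as $G$ is
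connected, so $Y$ is scalar. Therefore
$$
	\sup_K\|yKv\wedge Kv\|\ge c\inf_{\lambda\in\mathbb C}\|y-\lambda\|\ge c|y|/2,
$$
where we used that $y$ has eigenvalue one. As $|y|\ge\delta$ on $F$, the claim again
follows from Lemma~\ref{lem:small}.

Thus on $F$, outside an event of probability $Cm\gamma^c$, we have
$\|T-T'\|\ge\gamma^m\delta=\beta^{1/2}\delta$. This event does not depend on $z$. Some matrix
coefficient of $z^{mh}(w(U)-w'(U))$ with respect to unit vectors is then a
polynomial in $z$ of degree $2mh$, with leading coefficient of modulus at least
$\beta^{1/2}\delta$. It can have modulus at most $\beta\delta$ only within distance
$\beta^{1/4mh}$ of one of its roots. The latter has probability at most
$Cm\beta^{1/4mh}$.
\end{proof}

When all letters are fresh, we recover the bound of \cite{KR01}.

\begin{cor}
\label{cor:kr}
With probability at least $1-1/d$, every nonempty reduced word $w$ of length $m$
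satisfies $|w(U)|\ge\exp(-Cm^2\log d)$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:sep} with $w'$ empty and $\delta=1$, and sum over all $w$.
\end{proof}

We denote this event by $\mathcal D$. The corresponding event for words with
indices in a set $I$ is denoted by $\mathcal D_I$. For words of small degree, we can go to
much greater lengths.

\begin{cor}
\label{cor:sep}
There is a constant $c_0\in(0,1]$ such that for $\Lambda\ge C$ and $\delta\in(0,1]$, the
following holds with probability at least $1-e^{-c\sqrt\Lambda}$. For every $J$,
every $m\ge1$, and all admissible words $w,w'$ of degree $m$ and length at most
$c_0\Lambda/(m\log d)$,
$$
	s_1\ne s_1'\ \text{ or }\ \dist(x_0(U),x_0'(U))\ge\tfrac\delta2
	\quad\Longrightarrow\quad
	\dist(w(U),w'(U))\ge2e^{-\Lambda}\delta.
$$
\end{cor}

\begin{proof}
The statement depends only on the two words and on which of their letters are
fresh. For given $m$, there are at most $(4d+1)^{2c_0\Lambda/(m\log d)}$ such choices.
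By Lemma~\ref{lem:sep}, each fails with probability at most $Cme^{-c\Lambda/m}$. If
$c_0$ is small, the total is at most $Cme^{-c\Lambda/2m}$. As the degree is at most the
length, only $m\le\sqrt\Lambda$ can occur.
\end{proof}

\section{Dense approximate Schreier graphs are large}
\label{sec:dense}

In this section and the next, we fix $r$ and $L$ as in Theorem~\ref{thm:count},
where $C_0$ is sufficiently large. We set
$$
	\Lambda=\frac{L}{2r},\qquad\delta_j=e^{-j\Lambda},\qquad
	Q=\frac{c_0\Lambda}{12^r\log d},\qquad t=4^{-r}Q^{1-2^{-r}},
$$
and $D=\lceil Cr^2\log d\rceil$ for a sufficiently large $C$. Let $\mathcal E$ be the event that
Corollary~\ref{cor:sep} holds for each of $\delta=\delta_0,\ldots,\delta_{r-1}$. Then
$\PP[\mathcal E]\ge1-e^{-L^{1/3}}$. From now until the end of the proof of
Theorem~\ref{thm:count}, we work on $\mathcal E$.

\subsection{A finite model}

By \cite{GL17}, the group $\Ad G$ can be partitioned into cells of diameter at most
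$e^{-L}/2$ that all have the same measure, which is at least $ce^{-L\dim G}$. The
normalized overlaps of the cells with their left translates by $U_i$ form a doubly
stochastic matrix. By Birkhoff's theorem, its support contains a permutation.

Choose a point in each cell, and call these points \emph{vertices}. We obtain a
permutation $v\mapsto s\cdot v$ of the vertices for each letter $s$, with inverse
letters acting by inverse permutations, such that $\dist(s(U)v,s\cdot v)\le e^{-L}$.
Consequently
\begin{equation}
\label{eq:shadow}
	\dist(w(U)v,w\cdot v)\le ke^{-L}\quad\text{for every word $w$ of length }k.
\end{equation}

The following notion of a dense subgraph allows for a few auxiliary letters.
This flexibility is what will yield the sharp constant in Theorem~\ref{thm:count}.

\begin{defn}
A \emph{port system} consists of a partition $I_0\sqcup I_1$ of the indices, a nonempty
set $W$ of vertices, a set of pairs $(v,s)$ called \emph{ports}, where $v\in W$ and $s$
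has index in $I_1$, and a partition of the ports into \emph{links}. We require:
\begin{enumerate}[leftmargin=*,label=(P\arabic*)]
\item Every vertex in $W$ has at least $D$ ports.
\item If $(v,s)\ne(v',s')$ are in the same link, there is a word $x$ of length at most
two with indices in $I_0$ such that $s'^{-1}xs$ is reduced and
$s'^{-1}xs\cdot v=v'$.
\item The link of every port contains either another port with the same index, or
ports with at least $D$ distinct indices.
\end{enumerate}
\end{defn}

\begin{prop}
\label{prop:ports}
Every port system has $|W|\ge e^t$.
\end{prop}

\subsection{Proof of Proposition \ref{prop:ports}}

Put $\alpha_j=(6d)^{j-r}$.

\subsubsection*{\bf Classes}
Assign to each index in $I_1$ an independent uniformly random \emph{class} in
$\{1,\ldots,r\}$. The indices in $I_0$ have class $0$. The classes split each link into
\emph{groups}. Call $v\in W$ \emph{$j$-bad} if it has fewer than $8$ ports of class $j$,
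or if one of its ports of class $j$ is alone in its group.

By (P1), the ports of $v$ have at least $D/2$ distinct indices. By the Chernoff bound
and (P3), the probability that $v$ is $j$-bad is at most
$$
	e^{-D/16r}+2d(1-1/r)^{D-1}\le\alpha_0/r.
$$
We may therefore fix the classes so that for each $1\le j\le r$, at most $\alpha_0|W|$
vertices are $j$-bad.

\subsubsection*{\bf Clusters}
Let $m_j=\lfloor Q^{2^{-j-1}}\rfloor$ and $\lambda_0=M_0=1$, and define
$$
	\lambda_{j+1}=12m_j\lambda_j,\qquad
	M_{j+1}=\Big\lceil\tfrac12\alpha_0\big(2\lceil M_j/2d\rceil\big)^{m_j}\Big\rceil.
$$
As $\lambda_j\le12^jQ^{1-2^{-j}}$, we have
\begin{equation}
\label{eq:budget}
	12m_j^2\lambda_j\le c_0\Lambda/\log d\qquad\text{for }0\le j<r.
\end{equation}
A \emph{$j$-cluster} is a set of $M_j$ vertices at mutual distance at least $\delta_j$, any
two of which are joined by a word of length at most $\lambda_j$ whose letters have class at
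most $j$. We prove by induction on $0\le j\le r$ that
\begin{equation}
\label{eq:claim}
	\text{every $A\subseteq W$ with $|A|\ge\alpha_j|W|$ contains a $j$-cluster.}
\end{equation}
This is trivial for $j=0$. Assume it for some $j<r$, and write $M=M_j$ and $m=m_j$.
In the induction step, the letters of class $j+1$ are fresh, and we consider only
ports of this class.

\subsubsection*{\bf Pruning}
Using \eqref{eq:claim}, we extract disjoint $j$-clusters from the vertices that are not
$(j+1)$-bad, until the set $Z$ of uncovered vertices of $W$ satisfies
$|Z|\le2\alpha_j|W|$.

We now delete some of these clusters. At any time, call a port \emph{alive} if it lies
in a remaining cluster and so does another port of its group. Call a letter $s$
\emph{good} for a cluster if the cluster has at least $M/2d$ alive ports with letter $s$.
As long as some cluster has at most two good letters, we delete it.

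Suppose $k$ clusters are deleted. They contain at least $8Mk$ ports, which are of
three kinds.
\begin{itemize}[leftmargin=*]
\item Ports that are alive just before their cluster is deleted. There are at most
$2M+2d\cdot M/2d=3M$ of these in each cluster, and so at most $3Mk$ in total.
\item Ports that die when an earlier cluster is deleted. A deletion kills at most one
outside port in each group, and only in groups where the deleted cluster has an
alive port. So there are at most $3Mk$ of these.
\item Ports that are never alive. These belong to distinct groups, each of which has
a port in $Z$. So there are at most $2d|Z|$ of these.
\end{itemize}
Hence $Mk\le d|Z|$. The remaining clusters thus cover all but
$(d+1)|Z|\le\frac12\alpha_{j+1}|W|$ vertices of $W$. In particular, if
$|A|\ge\alpha_{j+1}|W|$, then at least a fraction $\frac12\alpha_0$ of the remaining clusters
meet $A$. We fix such a set $A$.

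\subsubsection*{\bf Chains}
Choose a permutation $\sigma$ of the alive ports that preserves the groups and has no
fixed points. A \emph{$\sigma$-chain} is a sequence $p_1,\ldots,p_m$ of alive ports such that
$p_{i+1}$ and $\sigma(p_i)$ lie in the same cluster and have different letters. It starts in
the cluster of $p_1$ and ends in the cluster of $\sigma(p_m)$. Every remaining cluster has
three good letters, so at least $(2\lceil M/2d\rceil)^m$ chains start in it.

By the pigeonhole principle, some cluster $C_*$ is the end of at least $M_{j+1}$ chains that
start in a cluster meeting $A$. Reversing them gives $M_{j+1}$ distinct $\sigma^{-1}$-chains that
start in $C_*$ and end in a cluster meeting $A$. For each of these, choose a
\emph{target} in $A$ that lies in its last cluster. We claim that the targets form a
$(j+1)$-cluster.

We can follow a chain from any vertex of its first cluster to its target. To do so, we
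alternate words inside the clusters with the words given by (P2). The resulting word has
length at most $(m+1)\lambda_j+4m\le6m\lambda_j$, and its letters have class at most $j+1$. So any
two targets are joined, by way of $C_*$, by such a word of length at most $\lambda_{j+1}$.

The word that follows a chain is admissible. Indeed, the words in (P2) are reduced. Moreover,
if one of them ends with $s'^{-1}$, the next one begins with a letter other than $s'$,
by the definition of a chain.

Consider two of the chains, with targets $a$ and $a'$. Let $(v,s)\ne(v',s')$ be the first
ports at which they differ. These lie in the same cluster. Let $w$ follow the rest of the
first chain from $v$ to $a$. Let $w'$ go from $v$ to $v'$ by a word $x_0'$ inside the
cluster, empty if $v=v'$, and then follow the rest of the second chain to $a'$. The words
$w,w'$ have the same degree, which is at most $2m$, and have length at most $6m\lambda_j$. By
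\eqref{eq:budget}, Corollary~\ref{cor:sep} applies to them.

If $v=v'$, then $s\ne s'$. If $v\ne v'$, then \eqref{eq:shadow} gives
$|x_0'(U)|\ge\delta_j-\lambda_je^{-L}\ge\delta_j/2$, while $x_0$ is empty. In either case
$\dist(w(U),w'(U))\ge2\delta_{j+1}$, and so
$$
	\dist(a,a')\ge2\delta_{j+1}-12m\lambda_je^{-L}\ge\delta_{j+1}.
$$
Here we used that $12m\lambda_je^{-L}\le Le^{-L}\le e^{-L/2}=\delta_r$. This proves \eqref{eq:claim}.

\subsubsection*{\bf The size of the clusters}
As $\alpha_r=1$, we conclude that $|W|\ge M_r$. Put $\omega=\log(2d/\alpha_0)\le Cr\log d$. Since
$L\ge C_0^r\log^3d$, we have $m_0\ge2^{r+3}\omega$. The definition of $M_j$ gives
$$
	\log M_1\ge m_0\log2-\omega\ge m_0/2,\qquad
	\log M_{j+1}\ge m_j(\log M_j-\omega).
$$
By induction, $\log M_j\ge2^{-j}m_0\cdots m_{j-1}\ge2\omega$ for $1\le j\le r$. Finally, we have
$m_0\cdots m_{r-1}\ge2^{-r}Q^{1-2^{-r}}$, so that $\log M_r\ge t$. \qed

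\section{Counting near relations}
\label{sec:count}

Let $V$ be a set of fewer than $e^t$ vertices. We aim to bound the norm of the adjacency
matrix $\mathcal A_V$ of the Schreier graph induced on $V$. A \emph{$2$-path} is a path in this
graph that is labeled by a reduced word of length two. A family of $2$-paths is
\emph{proper} if it is closed under reversal and no two of its members start at the same
vertex with the same letter.

\begin{lem}
\label{lem:twopaths}
A proper family whose members start at $n$ distinct vertices has at most $16Dn$ members.
\end{lem}

\begin{proof}
Suppose not. We will construct a port system with $W\subseteq V$, which contradicts
Proposition~\ref{prop:ports}.

First suppose that more than $8Dn$ members have a label of the form $ss$. Repeatedly delete
a vertex at which fewer than $D$ of these paths start, together with those paths and their
reversals. This deletes at most $2Dn$ paths, so some remain. Each remaining path from $v$ to
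$v'$ defines a link $\{(v,s),(v',s^{-1})\}$. This is a port system with $I_0=\varnothing$.

Otherwise, more than $8Dn$ members have a label $bs$ in which $b$ and $s$ have different
indices. By splitting the indices at random, we find a partition $I_0\sqcup I_1$ such that more
than $2Dn$ members have the index of $s$ in $I_1$ and that of $b$ in $I_0$. Each of these defines
a port $(v,s)$, where $v$ is its initial vertex. Put two ports in the same link when their paths
have the same final vertex. As the family is proper, two such paths have different last
letters $b\ne b'$. Thus (P2) holds with $x=b'^{-1}b$.

Now repeatedly delete any vertex with fewer than $D$ ports, and any port that violates (P3).
The first operation deletes at most $Dn$ ports in total. The second lowers the number of indices
in a link that has fewer than $D$ of them, so it occurs at most $D$ times in each of the at most
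$n$ links. Thus a nonempty port system remains.
\end{proof}

\begin{lem}
\label{lem:norm}
$\|\mathcal A_V\|\le2\sqrt{2d}+136D^{3/2}$.
\end{lem}

\begin{proof}
We use the following observation. Suppose that a graph has degrees at most $2d$, and that all
its induced subgraphs have average degree at most $D'$. Then its vertices can be ordered so that
each vertex has at most $D'$ edges leading to itself or to later vertices. Call these edges
\emph{forward}, and let $O$ be their adjacency matrix. The adjacency matrix of the graph is
bounded entrywise by $O+O^T$. As $O$ has row sums at most $D'$ and column sums at most $2d$, we
have $\|O\|\le\sqrt{2dD'}$.

By Lemma~\ref{lem:twopaths}, the observation applies with $D'=16D$ to the graph whose edges are
the members of a proper family. Hence the adjacency matrix of a proper family has norm at most
$2\sqrt{32dD}$.

It also applies to $\mathcal A_V$ with $D'=17D$. Indeed, take an induced subgraph with $n$ vertices
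and degree sum $E$, and pair up the edges leaving each vertex, omitting at most one. Each pair
defines a $2$-path through that vertex, together with its reversal. These form a proper family
with at least $E-n$ members, so $E\le17Dn$.

Let $O$ be the resulting matrix for $\mathcal A_V$. The entries of $O^TO$ count ordered pairs of
forward edges that leave a common vertex. The pairs of equal edges give a diagonal matrix with
entries at most $2d$. The pairs of distinct edges define $2$-paths. At each vertex, the unordered
pairs of distinct forward edges can be split into $17D$ matchings. Taking one matching at each
vertex gives a proper family. Therefore
$$
	\|O\|^2\le2d+34D\sqrt{32dD},
$$
so that $\|O\|\le\sqrt{2d}+68D^{3/2}$. It remains to use $\|\mathcal A_V\|\le2\|O\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Fix a vertex $v$, and let $V$ be the set of vertices that can be reached from $v$ in at most $2\ell$
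steps. For $\ell$ in the stated range, $|V|\le(2d+1)^{2\ell}<e^t$. If $w$ has length $2\ell$ and
$|w(U)|\le e^{-L}$, then $\dist(w\cdot v,v)\le3\ell e^{-L}$ by \eqref{eq:shadow}. Comparing volumes shows
that there are at most $C\ell^{\dim G}$ vertices this close to $v$. The number of words that lead from
$v$ to a given vertex is an entry of $\mathcal A_V^{2\ell}$. Thus
$R(\ell,L)\le C\ell^{\dim G}\|\mathcal A_V\|^{2\ell}$, and we conclude by Lemma~\ref{lem:norm}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fixed}]
Take $r=\lceil\log_2(4/\varepsilon)\rceil$, so that $(1+\varepsilon)(1-2^{-r})>1$. The first claim follows
from Theorem~\ref{thm:count} with $L=\ell^{1+\varepsilon}$ and the Borel--Cantelli lemma. The polynomial
factor is absorbed by increasing the constant in $x$.

For the second claim, apply the first with $\varepsilon/2$ in place of $\varepsilon$ and with
$\ell=\lceil(\log N_\pi)^{1-\varepsilon/2}\rceil$. Then \eqref{eq:large} holds for $L=\ell^{1+\varepsilon/2}$ when
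$N_\pi$ is large. By \eqref{eq:trace}, the fraction of eigenvalues outside $[-x-1,x+1]$ is at most
$2(x/(x+1))^{2\ell}$.
\end{proof}

\section{Removing one generator}
\label{sec:cavity}

Fix $\pi$. For a set $I$ of indices, put
$$
	A_I=\sum_{i\in I}B_i,\qquad B_i=\pi(U_i)+\pi(U_i)^*.
$$
Let $P_I(x)$ be the spectral projection of $A_I$ onto the eigenvalues of modulus at least $x$, and
let $\nu_I(x)=N_\pi^{-1}\tr P_I(x)$. When $I$ contains all indices, we write $\nu_\pi(x)$. We abbreviate
$I\setminus\{i\}$ to $I-i$.

In this section $d$ is sufficiently large, and
\begin{equation}
\label{eq:eta}
	d^{-1/9}\log d\le\eta\le1.
\end{equation}
Let $\kappa=5(d/\eta)^{1/4}$, so that $1\le\kappa\le\varrho$. Let $k$ be the smallest even integer with
$4d(1+\eta)^{-k}\le1$, so that $k\le C\eta^{-1}\log d$. For $i\in I$, let $\mathcal U_i$ consist of $g_i^{\pm1}$ and of
all reduced words $g_i^{\pm1}wg_i^{\pm1}$, with any choice of signs, where $w$ has length at most $k$ and
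indices in $I-i$.

\begin{lem}
\label{lem:cavity}
Let $x\ge(1+\eta)\varrho$ and $P_i=P_{I-i}(x-\kappa)$. Then
$$
	\nu_I(x)N_\pi\le d^{Ck}\sum_{i\in I}\sum_{u\in\mathcal U_i}
	\|P_i\pi(u(U))P_i\|_{\HS}^2.
$$
\end{lem}

\begin{proof}
Let $v$ be a unit eigenvector of $A_I$ whose eigenvalue satisfies $|\lambda|\ge x$. It suffices to show that
\begin{equation}
\label{eq:corr}
	\sum_{i\in I}\sum_{u\in\mathcal U_i}
	|\langle P_iv,\pi(u(U))P_iv\rangle|\ge d^{-Ck}.
\end{equation}
Indeed, the sum has at most $d^{Ck}$ terms, so we can apply Cauchy--Schwarz and then sum over an
orthonormal family of eigenvectors. The proof of \eqref{eq:corr} uses only that the matrices $\pi(U_i)$ are
unitary. Changing all their signs if needed, we may assume that $\lambda\ge x$.

Put $H_i=(\lambda-A_{I-i})^{-1}(1-P_i)$, with the inverse taken on the range of $1-P_i$. Then
$0\le H_i\le1/\kappa$. The eigenvalue equation gives $v=P_iv+H_iB_iv$, and so $\|v-P_iv\|\le2/\kappa$.
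Expanding, we obtain
\begin{equation}
\label{eq:expand}
	\langle v,B_iv\rangle\le\langle P_iv,B_iP_iv\rangle
	+2\langle P_iv,B_iH_iB_iP_iv\rangle+24/\kappa^2.
\end{equation}

We now bound $H_i$ by a polynomial. Let
$$
	p(a)=\sum_{j=0}^{k-1}\frac{a^j}{x^{j+1}}+\frac{a^k}{\kappa x^k}.
$$
For $|a|<x-\kappa$, we have $p(a)\ge(x-a)^{-1}\ge(\lambda-a)^{-1}$. Moreover, $p\ge0$ on $\mathbb R$. Indeed, as
$k$ is even, the sum over $j$ is nonnegative for $a\ge-x$, and is at least $-(a/x)^k/2x$ for $a<-x$. Hence
$H_i\le p(A_{I-i})$.

Expand $p(A_{I-i})=\sum_wc_w\pi(w(U))$ over reduced words. The coefficients are nonnegative and have sum at
most $d^{Ck}$. In a tree of degree at most $2d$, the number of closed walks of length $2j$ from a given
vertex is at most $\mathrm{Cat}_j(2d)^j\le\varrho^{2j}$, where $\mathrm{Cat}_j$ is the Catalan number. So the
coefficient of the empty word satisfies
$$
	c_e\le\frac{x-\sqrt{x^2-8d}}{4d}+(1+\eta)^{-k}.
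$$
The matrix $B_ip(A_{I-i})B_i$ equals $2c_e$ plus a combination of words in $\mathcal U_i$. Let $\Sigma$ denote
the left-hand side of \eqref{eq:corr}. Summing \eqref{eq:expand} over $i$ gives
$$
	x\le\lambda\le4dc_e+\frac{24d}{\kappa^2}+d^{Ck}\Sigma
	\le x-\sqrt{x^2-8d}+1+\sqrt{\eta d}+d^{Ck}\Sigma.
$$
As $\sqrt{x^2-8d}\ge4\sqrt{\eta d}$ and $\eta d\ge1$, this proves \eqref{eq:corr}.
\end{proof}

Iterating the lemma shows that a bound on the number of near relations makes outliers far
rarer than \eqref{eq:trace} suggests.

\begin{prop}
\label{prop:rare}
Fix $K\ge1$, and let $d$ be sufficiently large in terms of $K$ and $G$. Let $\eta$ satisfy \eqref{eq:eta},
let $\ell\ge(\eta^{-1}\log d)^4$ and $x\ge\varrho$, and put
$$
	E=\mathcal D\cap\{R(\ell,L)\le x^{2\ell}\}.
$$
Then for every $\pi$ that satisfies \eqref{eq:large},
$$
	\EE\big[\nu_\pi((1+\eta)^2x)1_E\big]\le(2d)^{-2K\ell}.
$$
\end{prop}

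\begin{proof}
Let $E_I$ be defined like $E$, but using only words with indices in $I$. Then $E_I\subseteq E_{I-i}$, and $E_{I-i}$
is independent of $U_i$. Put $x_j=(1+\eta)x+j\kappa$. The bound \eqref{eq:trace} holds equally for $A_I$, so on
$E_I$ we have
$$
	\nu_I(x_j)\le2(1+\eta)^{-2\ell}\le2e^{-\eta\ell}\qquad\text{for all }j\ge0.
$$
We apply Lemma~\ref{lem:cavity} at level $x_j$, and then Lemma~\ref{lem:rot} conditionally on all variables
other than $U_i$. On $\mathcal D_{I-i}$, the nontrivial words $w$ in the definition of $\mathcal U_i$ satisfy
$|w(U)|\ge e^{-Ck^2\log d}$. Therefore
$$
	\EE[\nu_I(x_j)1_{E_I}]\le e^{Ck^2\log d}
	\max_{i\in I}\EE\big[\nu_{I-i}(x_{j-1})^{1+c}1_{E_{I-i}}\big]
$$
for nonempty $I$, while $\nu_\varnothing(x_j)=0$.

Our assumption on $\ell$ ensures that $k^2\log d\le C\eta\ell/\log d$. Thus the quantities
$z_j=\max_I\EE[\nu_I(x_j)1_{E_I}]$ satisfy $z_j\le e^{-c\eta\ell}z_{j-1}$. For $b=\lceil CK\eta^{-1}\log d\rceil$, we
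obtain $z_b\le(2d)^{-2K\ell}$. Finally, \eqref{eq:eta} gives
$$
	b\kappa\le CK\eta^{-5/4}d^{1/4}\log d\le\eta\varrho,
$$
so that $x_b\le(1+\eta)^2x$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

We first use Proposition~\ref{prop:rare} to improve the count of near relations. In this section,
$K:=\lceil8C_1\rceil$.

\begin{lem}
\label{lem:amplify}
There is a constant $C_2$ with the following property. In the setting of Proposition~\ref{prop:rare}, put
$\ell'=K\ell$ and $L'=4C_1L+C_2\ell'\log d$. Then
$$
	\PP\big[E\cap\{R(\ell',L')>((1+\eta)^3x)^{2\ell'}\}\big]\le Ce^{-\eta\ell}.
$$
\end{lem}

\begin{proof}
Lemma~\ref{lem:test} with $L'$ in place of $L$ gives
$$
	cR(\ell',L')\le\sum_w\phi(w(U))=\sum_\pi a_\pi N_\pi^{-1}\tr A_\pi^{2\ell'},
$$
where $w$ ranges over the words of length $2\ell'$. The representations that violate \eqref{eq:large}
contribute at most
$$
	Ce^{-L'}e^{4C_1(L+\ell\log d)}(2d)^{2\ell'}\le1,
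$$
provided that $C_2$ is large. For all other $\pi$, Proposition~\ref{prop:rare} gives
$$
	\EE\big[N_\pi^{-1}\tr A_\pi^{2\ell'}1_E\big]\le((1+\eta)^2x)^{2\ell'}+1.
$$
The conclusion follows from Markov's inequality.
\end{proof}

The point of the lemma is that the ratio $q=L/(\ell\log d)$ is replaced by a ratio
\begin{equation}
\label{eq:ratio}
	q'\le q/2+C_2.
\end{equation}
We can now complete the proof.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove the upper bound here and the lower bound in Appendix~\ref{sec:lower}. We may assume that $d$ is large,
and we take the constant $C$ in the theorem to be large. Let $T$ be a power of two with
$$
	\tfrac12(\varepsilon^{-1}\log d)^C\le T\le\exp\exp(\varepsilon d^{1/10}).
$$
If such a $T$ exists, then $\varepsilon\ge d^{-1/10}$. We will treat all $\pi$ with $T\le\log N_\pi<2T$ at once. Define
$$
	r=\lceil\log_2\log_2T\rceil,\qquad q=(2C_0)^r\log d,\qquad
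	n=\lceil\log_2q\rceil,\qquad\eta=\frac{\varepsilon}{24n},
$$
and, with $C_3=C_1(2+2C_2)$,
$$
	\ell_0=\Big\lfloor\frac{T}{C_3K^n\log d}\Big\rfloor,\qquad L_0=q\ell_0\log d.
$$
The upper bound on $T$ gives $r\le4\varepsilon d^{1/10}$ and $n\le C\varepsilon d^{1/10}\log\log d$. Thus \eqref{eq:eta} holds. As
$K^n$ is at most a fixed power of $\log T\log d$, the lower bound on $T$ gives
$$
	\ell_0\ge\sqrt T\ge(\eta^{-1}\log d)^4.
$$

\emph{The initial count.} We have $L_0\le T$, and so $L_0^{2^{-r}}\le2$. By the choice of $q$,
Theorem~\ref{thm:count} applies to $(\ell_0,L_0)$. Note that $r^3\log^{3/2}d=o(\eta\sqrt d)$ and
$\eta\ell_0\ge\ell_0^{3/4}$. Therefore
$$
	R(\ell_0,L_0)\le((1+\eta)\varrho)^{2\ell_0}
$$
outside an event of probability $e^{-L_0^{1/3}}$.

\emph{Amplification.} We apply Lemma~\ref{lem:amplify} $n$ times. By \eqref{eq:ratio}, this gives $\ell=K^n\ell_0$ and
$L\le(1+2C_2)\ell\log d$ such that
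$$
	R(\ell,L)\le x^{2\ell},\qquad x=(1+\eta)^{3n+1}\varrho.
$$
This holds on $\mathcal D$, outside a further event of probability $Cne^{-\eta\ell_0}$.

\emph{Removing the last outliers.} Let $T\le\log N_\pi<2T$. By the choice of $C_3$, condition \eqref{eq:large} holds,
and $\ell\log d\ge T/2C_3$. We apply Proposition~\ref{prop:rare} with $8C_3$ in place of $K$. As a nonzero value of
$\nu_\pi$ is at least $1/N_\pi$, we obtain
$$
	\PP\big[E\cap\{\|A_\pi\|\ge(1+\eta)^2x\}\big]\le N_\pi e^{-8T}\le e^{-T}N_\pi^{-2}.
$$
By \eqref{eq:zeta}, the sum of these probabilities over $\pi$ is at most $Ce^{-T}$. Moreover,
$$
	(1+\eta)^2x\le e^{\varepsilon/4}\varrho\le(1+\varepsilon)\,2\sqrt{2d-1}.
$$

Thus on $\mathcal D$, the upper bound fails for some $\pi$ with $T\le\log N_\pi<2T$ with probability at most
$Ce^{-T^{1/10}}$. The sum over $T$ is at most $C/d$, and $\PP[\mathcal D]\ge1-1/d$.
\end{proof}

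\begin{proof}[Proof of Corollary \ref{cor:gap}]
Theorem~\ref{thm:main} with $\varepsilon=1$ covers the representations with $\log N_\pi\ge(\log d)^C$. For nontrivial $\pi$, the
matrices $B_i$ are independent, have mean zero, and have norm at most two. The matrix Hoeffding inequality
\cite[Theorem 1.3]{Tro12} therefore gives
$$
	\PP[\|A_\pi\|\ge x]\le2N_\pi e^{-x^2/32d}.
$$
Summing this bound over the remaining representations by means of \eqref{eq:zeta} completes the proof.
\end{proof}

\appendix

\section{Lower bounds}
\label{sec:lower}

The lower bound in Theorem~\ref{thm:main} holds on the event $\mathcal D$, and requires no upper bound on $N_\pi$. On this
event, every word of length $2\ell$ either reduces to the identity or satisfies $|w(U)|>e^{-L}$ with $L=C\ell^2\log d$. Suppose
that \eqref{eq:large} holds. Then the words of the second kind contribute at most one in modulus to
$N_\pi^{-1}\tr A_\pi^{2\ell}$. There are at least $\mathrm{Cat}_\ell(2d-1)^\ell$ words of the first kind, and
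$\mathrm{Cat}_\ell\ge4^\ell/4\ell^2$. Hence
$$
	\|A_\pi\|^{2\ell}\ge\mathrm{Cat}_\ell(2d-1)^\ell-1\ge
	\frac{(2\sqrt{2d-1})^{2\ell}}{8\ell^2}.
$$
Taking $\ell=\lceil C\varepsilon^{-2}\rceil$ gives $\|A_\pi\|\ge(1-\varepsilon)\,2\sqrt{2d-1}$ whenever $\log N_\pi\ge C\varepsilon^{-4}\log d$.

\end{document}
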